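# Universality at the origin for products of i.i.d. random matrices with finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akemann and Burda showed that the eigenvalues near the origin of a product of $n$ complex Ginibre matrices converge to a determinantal process with a ${}_0F_{n-1}$ kernel. They asked whether their microscopic limits persist for non-Gaussian entries. We prove that the origin limit does, for every $n$, assuming only that the entries have mean zero and variance one. All correlation functions converge, and real factors are covered too. Under the same assumption we prove universality of the smallest singular values of the product.

## 1. Introduction

Fix $n\ge1$. Let $X_1,\dots,X_n$ be independent $N\times N$ matrices, the entries of $X_j$ being i.i.d. copies of a complex random variable $\xi_j$ with
$$\mathbb E\xi_j=0,\qquad \mathbb E|\xi_j|^2=1. \tag{1}$$
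The laws of the $\xi_j$ do not depend on $N$. Put $P_N=X_n\cdots X_1$. We study the eigenvalues $\lambda_i$ of $P_N$ that are of order one. This is the microscopic scale at the origin.

### Previously known results

**Gaussian factors.** For complex Ginibre factors, Akemann and Burda [AB] showed that the eigenvalues are determinantal with kernel
$$K_N^{(n)}(z,w)=\frac1\pi\sqrt{g_n(|z|^2)\,g_n(|w|^2)}\ \sum_{k=0}^{N-1}\frac{(z\bar w)^k}{(k!)^n}. \tag{2}$$
Here $g_n(t)=G^{n,0}_{0,n}(t\,|\,0,\dots,0)$ is the density of a product of $n$ independent standard exponential variables. The case $n=2$ is due to Osborn [Osb]. The bulk and edge limits do not depend on $n$ (see also [LW]). At the origin one obtains a different kernel $K^{(n)}_\infty$ for each $n$, given by (2) with $N=\infty$. Real Gaussian factors are treated in [FI].

For complex Ginibre factors, Kuijlaars and Zhang [KZ] showed that the eigenvalues of $NP_N^*P_N$ converge to a determinantal process on $(0,\infty)$ with a Meijer $G$-kernel.

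**Non-Gaussian factors, $n\ge2$.** The global law is proved in [GT, OS], and local laws above the microscopic scale in [Ne, GNT]. The best microscopic result I know of is due to Kopel, O'Rourke and Vu [KOV]. They prove universality for subgaussian entries that match to four moments, in the bulk and at macroscopic distance from the origin. They note that their result does not reach the origin or the edge, and ask whether it can be extended there.

**One factor.** For $n=1$ the origin is a bulk point. Bulk universality without moment matching is known when all moments are finite [MO, Os1, DY], and for complex entries with $4+\varepsilon$ moments [Os2]. Tao and Vu [TV2] proved universality of the smallest singular values under a high moment assumption. With two moments only, the order of magnitude of the small singular values is known; see [FP] and its references.

**Ratios.** Vianna [Vi] recently proved universality at the origin for a ratio $X_1X_2^{-1}$. He assumes bounded densities, finiteness of all moments, and $\mathbb E\xi_j^2=0$.

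### The new result

If $|\mathbb E\xi_j^2|=1$, then $\xi_j$ is a constant phase times a real variable, and the phase only rotates the spectrum. So there is no loss in assuming that each $\xi_j$ has one of two *types*:

- **real type:** $\xi_j$ is real;
- **complex type:** $|\mathbb E\xi_j^2|<1$.

For a matrix $B$, let $\sigma(B)=(\sigma_1(B),\sigma_2(B),\dots)$ be its singular values in decreasing order, padded with zeros. Let $\mathrm{Hol}(\mathbb C)$ be the space of entire functions with locally uniform convergence. Define
$$F_N(z)=\det(I-zP_N^{-1}),\qquad S_N=\sigma\big(N^{-1/2}P_N^{-1}\big),$$
with $F_N=1$ and $S_N=0$ if $P_N$ is singular.

**Theorem.** *Assume only* (1)*, and let $N\to\infty$.*

**(a)** *The pair $(F_N,S_N)$ converges in law in $\mathrm{Hol}(\mathbb C)\times\ell^2$. The law of the limit $(F,S)$ depends only on the types of $\xi_1,\dots,\xi_n$.*

**(b)** *The point process $\sum_i\delta_{\lambda_i}$ converges in law, for the vague topology, to the zero process of $F$. For every $k$ and every $\varphi\in C_c(\mathbb C^k)$, the limit*
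$$\lim_{N\to\infty}\ \mathbb E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}\varphi(\lambda_{i_1},\dots,\lambda_{i_k}) \tag{3}$$
*exists, is finite, and is the same as for real or complex Ginibre factors of the same types.*

**(c)** *If all factors have complex type, then* (3) *equals*
$$\int_{\mathbb C^k}\varphi(z_1,\dots,z_k)\,\det\big[K^{(n)}_\infty(z_a,z_b)\big]_{a,b=1}^k\ d^2z_1\cdots d^2z_k,$$
*and the eigenvalues of $NP_N^*P_N$ converge in law to the Kuijlaars–Zhang process.*

This answers the questions of [AB, §7] and [KOV] at the origin. It needs no moment matching, density, symmetry, or moment beyond the second. For example, it applies to products of random sign matrices.

To my knowledge, for $n\ge2$ neither the eigenvalue limit nor the singular value limit was known for non-Gaussian i.i.d. factors. For $n=1$ the new feature is the moment assumption. In particular, Edelman's Gaussian laws [Ed] for the least singular value hold under (1) alone:
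$$\mathbb P\big(Ns_{\min}(X_1)^2>t\big)\longrightarrow\begin{cases}e^{-t/2-\sqrt t}&\text{(real type)},\\ e^{-t}&\text{(complex type)}.\end{cases}$$
The theorem concerns the origin only. It does not address the rest of the bulk or the outer edge, and it gives no rate of convergence.

### Method and credit

Permuting the columns of $X_j$ does not change its law. We may therefore insert independent uniform permutation matrices between the factors of $P_N^{-1}$. Each $X_j^{-1}/\sqrt N$ is close to a matrix of bounded rank with delocalized singular vectors (Section 4). The permutations make the overlaps between these vectors asymptotically Gaussian, and Schur orthogonality for the symmetric group controls the error in the determinant (Section 5).

Several ingredients have precedents.

- Proving convergence of a characteristic polynomial through its coefficients follows [BCG].
- Truncating such a determinant to finitely many hard-edge singular values and a Gaussian array appears in [Vi]. There the array comes from the independent entries of the second matrix, which has no counterpart for a product.
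- Sampling rows of the inverse is the idea of [TV2].
- Delocalization of normal vectors for subgaussian entries is studied in [NV].
- Versions of Lemma 1(c), and of the removal of long columns in Lemma 3, appear in [FP].
- Averaging over signed permutations is used for symmetric entries in [Hä].

## 2. Conventions and quoted results

We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_2$ for the Hilbert–Schmidt norm, and $\|\cdot\|_1$ for the trace norm. Constants $c,C>0$ may depend on $n$ and on the entry laws, but not on $N$. Put
$$\omega=N^{-1/2}(1,\dots,1)^T,\qquad D=I+(N^{1/4}-1)\,\omega\omega^*.$$
For an $N\times N$ matrix $A$, let $\rho(A)$ be the largest norm of a row or column, and set
$$\eta(A)=N^{1/4}\big(\rho(A)+\|A\omega\|+\|A^*\omega\|\big)+N^{1/2}|\omega^*A\omega|,\qquad \zeta(A)=\|AA^T\|_2+\|A^TA\|_2 .$$
Expanding $DAD$ gives
$$\|DAD-A\|_2\le\eta(A),\qquad \operatorname{rank}(DAD-A)\le2. \tag{4}$$

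Besides textbook facts, the proof of (a) and (b) uses four results.

**(Q1)** [TV1, Theorem 2.1] Let $X$ be an $N\times N$ matrix with i.i.d. complex entries of finite nonzero variance. For every $p$ there are $B,C$ such that $\mathbb P(X\text{ is singular or }\|X^{-1}\|\ge N^B)\le CN^{-p}$.

**(Q2)** [Ta] Let $f$ be a convex 1-Lipschitz function of independent complex variables bounded by $L$, and let $M$ be its median. Then $\mathbb P(|f-M|\ge t)\le4e^{-ct^2/L^2}$ with an absolute constant $c$.

**(Q3)** [Ho] Let $b$ be a real $N\times N$ matrix, $b^\circ=(I-\omega\omega^*)b(I-\omega\omega^*)$, and $\pi$ a uniform permutation. Then $Z=\sum_ib_{i\pi(i)}$ has mean $\omega^*b\omega$ and variance $\|b^\circ\|_2^2/(N-1)$. If the variance tends to $v$ and $\max|b^\circ_{il}|\to0$, then $Z-\mathbb EZ\Rightarrow\mathcal N(0,v)$.

**(Q4)** [FH, Proposition 3.12 and Exercise 4.6] The representations $\Lambda^k(\omega^\perp)$, $0\le k\le N-1$, of the symmetric group are irreducible and pairwise inequivalent.

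We also use the following consequence of the completeness of the Prokhorov metric.

**(AP)** In a complete separable metric space, suppose that $Y_N^{[r]}\Rightarrow Y^{[r]}$ for each $r$, and that $\lim_r\limsup_N\mathbb P(d(Y_N,Y_N^{[r]})>\varepsilon)=0$ for each $\varepsilon>0$. Then $Y^{[r]}$ converges in law as $r\to\infty$, and $Y_N$ converges in law to the same limit.

Call nonnegative random variables $Z_N$ **light** if $\sup_N\mathbb E\min(Z_N,N)^p<\infty$ for every $p$. Equivalently, for every $p$ we have $\mathbb P(Z_N>t)\le C_pt^{-p}$ whenever $1\le t\le N$. Sums and products of light variables are light.

## 3. One random vector

In Sections 3 and 4 we fix one variable $\xi$ satisfying (1), and put $\tau=\mathbb E\xi^2$.

**Lemma 1.** *Let $x\in\mathbb C^N$ have i.i.d. coordinates distributed as $\xi$.*

(a) *The variables $\|Bx\|^2$, over all $N$ and all matrices $B$ with $\|B\|_2=1$, have mean $1$ and are uniformly integrable.*

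(b) *For every $\varepsilon>0$ and every $N\times N$ matrix $B$,*
$$\mathbb E|x^*Bx-\operatorname{tr}B|+\mathbb E|x^TBx-\tau\operatorname{tr}B|\le C_\varepsilon\|B\|_2+\varepsilon\|B\|_1 .$$

(c) *If $Q$ is an orthogonal projection of rank at least $d$, then $\mathbb P(\|Qx\|^2\le cd)\le Ce^{-cd}$.*

(d) *If $\|v\|=1$ and $t\ge0$, then $\mathbb P(|v^*x|\le t)\le C(t+\|v\|_\infty)$.*

*Proof.* Given $\delta\in(0,1)$, write $\xi=\xi'+\xi''$ with both parts centred, $\xi'$ bounded, and $\mathbb E|\xi''|^2\le\delta^2$. Split $x=x'+x''$ accordingly. Expanding the square shows that $x'^*Bx'$ and $x'^TBx'$ have variance at most $C_\delta\|B\|_2^2$.

If $\|B\|_2=1$, it follows that $\mathbb E\|Bx'\|^4\le C_\delta$. Also $\mathbb E\|Bx''\|^2\le\delta^2$. This proves (a).

The singular value decomposition of $B$ and Cauchy–Schwarz give $\mathbb E|x^*Bx-x'^*Bx'|\le C\delta\|B\|_1$, and likewise with transposes. Together with the variance bound, this proves (b).

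For (c) and (d), choose $L$ such that $\mathbb P(|\xi|\le L)\ge1/2$ and the variance $v_0$ of $\xi$ given $|\xi|\le L$ is positive. Let $J=\{i:|x_i|\le L\}$. Given $J$ and $(x_i)_{i\notin J}$, the remaining coordinates are independent, bounded by $L$, and have variance $v_0$.

In (c), let $r=\operatorname{rank}Q$. Since $\sum Q_{ii}=r$ and $0\le Q_{ii}\le1$, Hoeffding's inequality gives $\sum_{i\in J}Q_{ii}\ge r/4$ outside probability $e^{-r/8}$. In that case $\|Qx\|$ has conditional second moment at least $v_0r/4$. By (Q2), its conditional median is at least $\sqrt{v_0r}/2-CL$. A second use of (Q2) proves (c) for large $r$, and small $r$ is absorbed in $C$.

In (d), Chebyshev's inequality gives $\sum_{i\in J}|v_i|^2\ge1/4$ outside probability $4\|v\|_\infty^2$. In that case the real or the imaginary part of $\sum_{i\in J}\bar v_ix_i$ has conditional variance at least $v_0/8$. Its summands are bounded by $L\|v\|_\infty$, so the Berry–Esseen theorem gives (d). ∎

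## 4. The inverse of one factor

Let $X$ have i.i.d. entries distributed as $\xi$, and let $x_1,\dots,x_N$ be its columns. For $0\le m\le N$, let $Q_m$ be the orthogonal projection onto $\operatorname{span}(x_{m+1},\dots,x_N)^\perp$, and let $\mathcal E_m=\{\operatorname{rank}Q_m=m\}$. Thus $Q_N=I$ and $\mathcal E_{m-1}\subset\mathcal E_m$. The event $\mathcal E=\mathcal E_0$ says that $X$ is invertible. By (Q1), $\mathbb P(\mathcal E^c)=O(N^{-p})$ for every $p$.

On $\mathcal E$, let $a_1,\dots,a_N$ be the rows of $X^{-1}$, and put
$$A=N^{-1/2}X^{-1},\qquad q_i=\|a_i\|^2/\|A\|_2^2,\qquad\text{so that }\ \sum_iq_i=N.$$
Off $\mathcal E$, set $a_i$, $A$ and $q_i$ to zero. The rows $a_i$ are exchangeable, and $A^T$ has the same law as $A$. On $\mathcal E$, the vector $a_i^*$ is orthogonal to all columns other than $x_i$, and $1/\|a_i\|$ is the distance from $x_i$ to their span.

### Normal spaces

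**Lemma 2.** (a) *For every integer $p\ge1$, every $\varepsilon\in(0,1)$, every deterministic unit vector $u$, and $1\le m\le N$,*
$$\mathbb E\big[\|Q_mu\|^{2p};\mathcal E_m\big]\le C_{p,\varepsilon}\,(m/N)^{p-\varepsilon}.$$
(b) *If $|\tau|<1$, then $\mathbb E[\|Q_m\overline{Q_m}\|_2^2;\mathcal E_m]\to0$ as $N\to\infty$, for each fixed $m$.*

*Proof.* We reveal the columns one at a time. Condition on values of $x_{m+1},\dots,x_N$ for which $\mathcal E_m$ holds, and write $Q=Q_m$ and $x=x_m$. Then
$$Q_{m-1}=Q-ww^*,\qquad w=Qx/\|Qx\|,$$
with $w=0$ if $Qx=0$.

Call an event *typical* if its conditional probability tends to $1$ as $m\to\infty$, uniformly in $N$, $Q$ and $u$. Fix $\delta\in(0,1)$. By Lemma 1(b), the event $|\,\|Qx\|^2/m-1|\le\delta$ is typical. Lemma 1(a) gives the following rule.

> $(*)$ Let $\|B\|_2=1$ and let $\alpha,\beta\ge0$ be constants. If $\Delta\ge0$ always, and $\Delta\ge\alpha\|Bx\|^2-\beta$ on a typical event, then $\mathbb E\Delta\ge\alpha-\beta-o(1)$ as $m\to\infty$.

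(a) If $Qu=0$, then $Q_{m-1}u=0$. Otherwise put $B=(Qu)^*/\|Qu\|$ and $t=\|Bw\|^2$. Then $\|Q_{m-1}u\|^2=(1-t)\|Qu\|^2$, and $t=\|Bx\|^2/\|Qx\|^2$ when $Qx\neq0$.

The event $\|Bx\|^2\le\sqrt m$ is typical. So typically $t=O(m^{-1/2})$, and
$$\Delta:=m\big(1-(1-t)^p\big)\ge p(1-\delta)^2\|Bx\|^2 .$$
Take $\delta$ small and apply $(*)$. There is then an $m_0=m_0(p,\varepsilon)$ such that, for $m>m_0$,
$$\mathbb E\big[\|Q_{m-1}u\|^{2p};\mathcal E_{m-1}\big]\le\Big(1-\frac{p-\varepsilon}m\Big)\,\mathbb E\big[\|Q_mu\|^{2p};\mathcal E_m\big].$$
Iterate from $m=N$. For the remaining steps $m\le m_0$, use $Q_{m-1}\le Q_m$.

(b) Let $t_m=\operatorname{tr}(Q_m\overline{Q_m})=\|Q_m\overline{Q_m}\|_2^2$. Then $0\le t_{m-1}\le t_m$ and
$$t_{m-1}=t_m-2\|\bar Qw\|^2+|w^Tw|^2 .$$
Suppose $t_m>0$, and put $B=\bar QQ/\sqrt{t_m}$. Then $\|B\|_2=1$ and $|\operatorname{tr}B|\le\|B\|_1\le\sqrt m$. Since $Q^T=\bar Q$, for $Qx\ne0$ we have
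$$\Delta:=m\,\frac{t_m-t_{m-1}}{t_m}=\frac{2m\|Bx\|^2}{\|Qx\|^2}-\frac{m\,|x^TBx|^2}{\|Qx\|^4}.$$
By Lemma 1(b), typically $|x^TBx|\le(|\tau|+\delta)\sqrt m$.

Fix $\kappa$ with $1<\kappa<2-|\tau|^2$. For small $\delta$, the rule $(*)$ gives $\mathbb E\Delta\ge\kappa$ for all large $m$. Iterating as in (a), starting from $t_N=N$, we get $\mathbb E[t_m;\mathcal E_m]\le CN(m/N)^\kappa\to0$. ∎

Apply (a) with $p=4$ and $\varepsilon=1/3$ to the coordinate vectors $e_i$, and sum over $i$. For fixed $m$ this gives
$$\mathbb E\big[\max_i\|Q_me_i\|;\mathcal E_m\big]\le C_mN^{-1/3}. \tag{5}$$

### No row of the inverse dominates

**Lemma 3.** $\mathbb P(q_1>K)\le Ce^{-cK}$ *for all $K\geq 0$.*

*Proof.* We first show that there is $c_1\in(0,1]$ such that, for $2\le s\le N$,
$$\mathbb P\Big(\mathcal E,\ \sum_{j=2}^sq_j<c_1q_1\Big)\le Ce^{-cs}. \tag{6}$$

Put $y_j=Q_sx_j$ for $j\le s$. On $\mathcal E$, write $y_1=\sum_{j=2}^sb_jy_j+h$ with $h\perp y_2,\dots,y_s$. Then $\|h\|=1/\|a_1\|$. For $j,l\le s$ we have $a_j=a_jQ_s$, hence $a_jy_l=\delta_{jl}$. So $a_jh=-b_j$ for $2\le j\le s$, and therefore
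$$\sum_{j=2}^s\|a_j\|^2\ge\|b\|^2\|a_1\|^2 .$$
It remains to bound $\|b\|$ from below.

Let $J=\{2\le j\le s:\|y_j\|^2\le8s\}$. Given $Q_s$ of rank $s$, the indices belong to $J$ independently, each with probability at least $7/8$. Thus $|J|\ge s/2$ outside probability $Ce^{-cs}$.

The matrix $Y_J$ with columns $y_j$, $j\in J$, satisfies $\|Y_J\|_2^2\le8s^2$. So at most $s/4$ of its singular values exceed $\sqrt{32s}$. Let $V$ be the span of the corresponding left singular vectors and of the $y_j$ with $2\le j\le s$, $j\notin J$. Let $R$ be the orthogonal projection onto $\operatorname{span}(y_2,\dots,y_s)\cap V^\perp$.

The projection $R$ depends only on $x_2,\dots,x_N$. On $\mathcal E_1\cap\{|J|\ge s/2\}$ its rank is at least $|J|-s/4\ge s/4$. By Lemma 1(c), we then have $\|Rx_1\|^2\ge cs$ outside probability $Ce^{-cs}$. On the other hand, on $\mathcal E$,
$$\|Rx_1\|=\|Ry_1\|=\|RY_Jb_J\|\le\sqrt{32s}\,\|b\| .$$
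This proves (6).

Now let $4/c_1\le K\le N$ and $s=\lfloor c_1K/2\rfloor$. By exchangeability, for $j\ge2$,
$$\mathbb E[q_j;\,q_1>K]=\mathbb E\Big[\frac{N-q_1}{N-1};\,q_1>K\Big]\le\mathbb P(q_1>K).$$
So (6) and Markov's inequality give
$$\mathbb P(q_1>K)\le Ce^{-cs}+\frac s{c_1K}\,\mathbb P(q_1>K)\le Ce^{-cs}+\tfrac12\,\mathbb P(q_1>K).$$
This proves the lemma in this range. Smaller $K$ is absorbed in $C$, and $q_1\le N$ always. ∎

### Size, approximate rank and delocalization

**Lemma 4.**

(a) *$\log(1+\|A\|_2)$ is light. In particular, $\|A\|_2$ is tight.*

(b) *There is $C$ such that $\mathbb P(\|A(I-Q_m)\|_2^2>C/m)\le C_pm^{-p}$ for all $p$ and all $1\le m\le N$. The same bound holds with $\sum_{l>m}\sigma_l(A)^2$ in place of $\|A(I-Q_m)\|_2^2$.*

(c) *$\mathbb P(\eta(A)>N^{-1/5})\le CN^{-c}$.*

(d) *If $|\tau|<1$, then $\zeta(A)\to0$ in probability.*

*Proof.* (a) For $t>0$,
$$\|A\|_2^2=\frac1N\sum_i\|a_i\|^2\le t^2+\|A\|_2^2\cdot\frac1N\sum_iq_i\mathbf 1_{\{\|a_i\|>t\}} .$$
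If $\|A\|_2>2t$, the last average exceeds $1/2$. By Markov's inequality, Cauchy–Schwarz and Lemma 3,
$$\mathbb P(\|A\|_2>2t)\le C\,\mathbb P(\|a_1\|>t)^{1/2}.$$
On $\mathcal E$ we have $1/\|a_1\|=|v^*x_1|$, where the unit vector $v$ spans the range of $Q_1$ and depends only on $x_2,\dots,x_N$. Lemma 1(d) and (5) therefore give
$$\mathbb P(\|A\|_2>2t)\le C\big(t^{-1/2}+N^{-1/6}\big). \tag{7}$$

Fix $p$, and take $B$ from (Q1). For $1\le u\le B\log N$, (7) gives $\mathbb P(\|A\|_2>e^u)\le C_pu^{-p}$. For $B\log N<u\le N$, the same bound follows from (Q1), because $\|A\|_2\le\|X^{-1}\|$. This proves (a).

(b) The first $m$ rows of $X^{-1}(I-Q_m)$ vanish. For $i>m$, let $Q^{(i)}$ be the orthogonal projection onto $\operatorname{span}(x_l:l>m,\ l\ne i)^\perp$. It is independent of $x_i$ and distributed as $Q_{m+1}$. On $\mathcal E$,
$$a_i(I-Q_m)=\frac{(Q^{(i)}x_i)^*}{\|Q^{(i)}x_i\|^2}. \tag{8}$$
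Indeed, both sides vanish on the range of $Q_m$ and take the value $\delta_{il}$ on $x_l$ for $l>m$.

This row also has norm at most $\|a_i\|$. With $c$ from Lemma 1(c), it follows that
$$\|A(I-Q_m)\|_2^2\le\frac1{cm}+\|A\|_2^2\,Z_m,\qquad Z_m=\frac1N\sum_{i>m}q_i\mathbf 1_{\{\|Q^{(i)}x_i\|^2\le cm\}} .$$
Lemmas 1(c) and 3 with Cauchy–Schwarz give $\mathbb EZ_m\le Ce^{-c_2m}$ for some $c_2\in(0,1)$. Hence, by (a),
$$\mathbb P\big(\|A\|_2^2Z_m>1/m\big)\le\mathbb P\big(\|A\|_2^2>e^{c_2m/2}\big)+Cme^{-c_2m/2}\le C_pm^{-p}.$$
Finally, $AQ_m$ has rank at most $m$, so $\sum_{l>m}\sigma_l(A)^2\le\|A(I-Q_m)\|_2^2$.

(c) Write $Z\prec\theta_N$ if for every $\varepsilon>0$ there is $c>0$ with $\mathbb P(\mathcal E,\ Z>N^\varepsilon\theta_N)=O(N^{-c})$. By (7), $\|A\|_2\prec1$. By Lemma 3, $\max_iq_i\prec1$. Hence $\max_i\|a_i\|\prec1$.

On $\mathcal E$ we have $|a_1\omega|/\|a_1\|=\|Q_1\omega\|$. Lemma 2(a) with $p=1$, exchangeability and Markov's inequality give $\sum_i|a_i\omega|^2/\|a_i\|^2\prec1$. Thus $\|X^{-1}\omega\|\prec1$. Applying these bounds also to $X^T$, we obtain
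$$\rho(A)+\|A\omega\|+\|A^*\omega\|\prec N^{-1/2}. \tag{9}$$

For the last term of $\eta(A)$, take $m=\lfloor\sqrt N\rfloor$ and write
$$N^{1/2}|\omega^*A\omega|=|\omega^*X^{-1}\omega|\le\|\omega^*X^{-1}\|\,\|Q_m\omega\|+\|X^{-1}(I-Q_m)\omega\| .$$
The first term on the right is $\prec N^{-1/4}$, by (9) and Lemma 2(a). By (8), the square of the second is
$$\sum_{i>m}\frac{|x_i^*Q^{(i)}\omega|^2}{\|Q^{(i)}x_i\|^4}.$$
Outside probability $CNe^{-cm}$, all denominators exceed $(cm)^2$. By independence of $x_i$ and $Q^{(i)}$, each numerator satisfies
$$\mathbb E\big[|x_i^*Q^{(i)}\omega|^2;\mathcal E\big]\le\mathbb E\big[\|Q_{m+1}\omega\|^2;\mathcal E_{m+1}\big]\le C_\varepsilon(m/N)^{1-\varepsilon}.$$
So the sum is $\prec1/m$. Altogether $\eta(A)\prec N^{-1/4}$, which proves (c).

(d) We have
$$\|AA^T\|_2\le\|A\|_2^2\,\|Q_m\overline{Q_m}\|_2+2\|A\|_2\,\|A(I-Q_m)\|_2 .$$
Let $N\to\infty$ and then $m\to\infty$, using (a), (b) and Lemma 2(b). Transposition gives the same conclusion for $A^TA$. ∎

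### The hard edge of one factor

**Proposition 5.** *The sequence $\sigma(A)$ converges in law in $\ell^2$. The limit law depends only on the type of $\xi$.*

*Proof.* Fix $s$, and let $B_s$ be the matrix with rows $a_1/\sqrt s,\dots,a_s/\sqrt s$. Put $H_i=(a_i^*a_i-A^*A)/\|A\|_2^2$ on $\mathcal E$, and $H_i=0$ otherwise. The $H_i$ are exchangeable and sum to zero, so $\mathbb E\operatorname{tr}H_1H_2\le0$. Also $\sum_i\|H_i\|_2^2\le\sum_iq_i^2$. By Lemma 3,
$$\mathbb E\Big[\frac{\|B_s^*B_s-A^*A\|_2^2}{\|A\|_2^4};\mathcal E\Big]=\mathbb E\Big\|\frac1s\sum_{i\le s}H_i\Big\|_2^2\le\frac{\mathbb Eq_1^2}s\le\frac Cs .$$
Weyl's inequality gives $\|\sigma(B_s)-\sigma(A)\|_\infty^2\le\|B_s^*B_s-A^*A\|$. Since $\|A\|_2$ is tight, for every $\varepsilon>0$,
$$\lim_{s\to\infty}\limsup_{N\to\infty}\mathbb P\big(\|\sigma(B_s)-\sigma(A)\|_\infty>\varepsilon\big)=0. \tag{10}$$

On $\mathcal E_s$, choose an $s\times N$ matrix $W$ with $WW^*=I$ and $W^*W=Q_s$. Choose it as a measurable function of $x_{s+1},\dots,x_N$, and real if $\xi$ is real. Put $M=W[x_1,\dots,x_s]$. On $\mathcal E$ we have $\sqrt s\,B_s=M^{-1}W$.

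Given $W$, the columns of $M$ are independent and centred, with covariance $I$ and pseudo-covariance $\tau WW^T$. By (5), the largest column norm of $W$ tends to $0$ in probability, which gives Lindeberg's condition. For complex type, Lemma 2(b) shows that $\|WW^T\|_2=\|Q_s\overline{Q_s}\|_2\to0$ in probability.

So $M$ converges in law to an $s\times s$ Ginibre matrix $G$ of the same type as $\xi$. Since $G$ is almost surely invertible, $\sigma(B_s)\Rightarrow\sigma(G^{-1}/\sqrt s)$.

By (10) and (AP), $\sigma(A)$ converges in law in the sequence space $c_0$, to a limit that depends only on the type. Lemma 4(a),(b) gives tightness in $\ell^2$, so the convergence holds in $\ell^2$. ∎

## 5. Random permutations between deterministic matrices

In this section $A_1,\dots,A_n$ are deterministic $N\times N$ matrices, and $\Pi_1,\dots,\Pi_n$ are independent uniform permutation matrices. Put
$$T=N^{n/2}\,\Pi_1A_1\cdots\Pi_nA_n,\qquad f(z)=\det(I-zT)=\sum_{k\ge0}(-z)^k\gamma_k .$$
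Then $\gamma_0=1$ and $\gamma_k=\operatorname{tr}T^{\wedge k}$, where $B^{\wedge k}$ denotes the action of $B$ on $\Lambda^k\mathbb C^N$.

**Lemma 6.** *For $1\le k\le N$ and any operators $B_1,\dots,B_n$ on $\Lambda^k\mathbb C^N$,*
$$N^{nk}\,\mathbb E\big|\operatorname{tr}(\Pi_1^{\wedge k}B_1\cdots\Pi_n^{\wedge k}B_n)\big|^2\le\prod_{j=1}^n(k+1)k^k\,\|D^{\wedge k}B_jD^{\wedge k}\|_2^2 .$$

*Proof.* Decompose $\Lambda^k\mathbb C^N=\mathcal H_0\oplus\mathcal H_1$, where $\mathcal H_0=\Lambda^k(\omega^\perp)$ and $\mathcal H_1=\omega\wedge\Lambda^{k-1}(\omega^\perp)$. If $k=N$, omit $\mathcal H_0$. By (Q4), these are inequivalent irreducible representations, of dimensions $d_0=\binom{N-1}k$ and $d_1=\binom{N-1}{k-1}$. Let $B_j^{ab}$ be the corresponding blocks of $B_j$.

Expand the trace in orthonormal bases of $\mathcal H_0$ and $\mathcal H_1$. By Schur orthogonality, the entries of the two diagonal blocks of $\Pi_j^{\wedge k}$ are mutually orthogonal random variables, and those in block $a$ have second moment $1/d_a$. By independence, the expectation in the lemma equals
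$$\sum_{a\in\{0,1\}^n}\ \prod_{j=1}^n\frac{\|B_j^{a_ja_{j+1}}\|_2^2}{\sqrt{d_{a_j}d_{a_{j+1}}}}\ \le\ \prod_{j=1}^n\ \sum_{a,b}\frac{\|B_j^{ab}\|_2^2}{\sqrt{d_ad_b}},\qquad\text{where } a_{n+1}=a_1 .$$

We have $\binom Nk/d_0=N/(N-k)\le k+1$ for $k<N$, and $\binom Nk/d_1=N/k\le N$. Also $\binom Nk\ge(N/k)^k$. Hence $N^k/d_a\le(k+1)k^kN^a$ for $a=0,1$.

Finally, $D^{\wedge k}$ acts on $\mathcal H_a$ as the scalar $N^{a/4}$, so
$$\|D^{\wedge k}B_jD^{\wedge k}\|_2^2=\sum_{a,b}N^{(a+b)/2}\|B_j^{ab}\|_2^2 .$$
Combining these facts proves the lemma. ∎

**Lemma 7.** (a) *For every $R>0$ there is $\delta=\delta(R,n)\in(0,1)$ with the following property. Suppose that $H\ge1$, that $m\ge1$ is an integer, and that for all $j$*
$$\|DA_jD\|_2^2\le H,\qquad\sum_{l>m}\sigma_l(DA_jD)^2\le\delta .$$
*Then $\mathbb E\sup_{|z|\le R}|f(z)|\le2\,(2mH/\delta)^{nm/2}$.*

(b) *Let $T'$ and $\gamma_k'$ be built from matrices $A_j'$ and the same permutations. Suppose that all $\|DA_jD\|_2$ and $\|DA_j'D\|_2$ are at most $M$. Then for each $k\geq1$,*
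$$\mathbb E|\gamma_k-\gamma_k'|^2+N^{-1}\,\mathbb E\|T-T'\|_2^2\le C_{k,M}\max_j\|D(A_j-A_j')D\|_2^2 .$$

*Proof.* (a) Let $y_l=\sigma_l(DA_jD)^2$. Then $\|(DA_jD)^{\wedge k}\|_2^2$ is the $k$-th elementary symmetric function of the $y_l$. For every $t>0$ it is therefore at most
$$t^{-k}\prod_l(1+ty_l)\le t^{-k}(1+tH)^me^{t\delta}.$$
Take $t=k/\delta$, and use $k^m\le m^me^k$ and $k+1\le e^k$. This gives
$$(k+1)k^k\,\|(DA_jD)^{\wedge k}\|_2^2\le(e^3\delta)^k(2mH/\delta)^m .$$
By Lemma 6, $\mathbb E|\gamma_k|\le(e^3\delta)^{nk/2}(2mH/\delta)^{nm/2}$. Choose $\delta$ with $R(e^3\delta)^{n/2}\le1/2$, and sum over $k$.

(b) Replace $A_j$ by $A_j'$ one index at a time. For the coefficients, apply Lemma 6 together with
$$\|B^{\wedge k}-B'^{\wedge k}\|_2\le\|B^{\otimes k}-B'^{\otimes k}\|_2\le kM^{k-1}\|B-B'\|_2,$$
where $B=DA_jD$ and $B'=DA_j'D$.

For $T-T'$, put $E=I-\omega\omega^*$. Schur orthogonality on $\mathbb C\omega\oplus\omega^\perp$ gives, for any matrices $B,B'$ and $N\ge2$,
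$$N\,\mathbb E\|B\Pi_jB'\|_2^2=N\|B\omega\|^2\|\omega^*B'\|^2+\frac N{N-1}\|BE\|_2^2\|EB'\|_2^2\le2\|BD\|_2^2\|DB'\|_2^2 .$$
Apply this successively to $\Pi_2,\dots,\Pi_n$, and use $\|D^{-1}\|\le1$. We get
$$N^{n-1}\,\mathbb E\|\Pi_1B_1\cdots\Pi_nB_n\|_2^2\le2^{n-1}\prod_j\|DB_jD\|_2^2 .$$
This bounds each of the $n$ terms in the telescoping sum for $T-T'$. ∎

**Proposition 8.** *Assign a type, real or complex, to each index $j$. Suppose that, as $N\to\infty$, for each $j$:*

- *$\sigma(A_j)\to\alpha_j$ in $\ell^2$, and $\eta(A_j)\to0$;*
- *$A_j$ is real if $j$ has real type, and $\zeta(A_j)\to0$ if $j$ has complex type.*

*Then $(f,\sigma(T/\sqrt N))$ converges in law in $\mathrm{Hol}(\mathbb C)\times\ell^2$. The limit law depends only on $\alpha_1,\dots,\alpha_n$ and the types.*

*Proof.* **Step 1: truncation.** Fix $r$. Let $r_j$ be the number of nonzero terms among the first $r$ terms of $\alpha_j$. Let $A_j^{[r]}=U_j\Sigma_jV_j^*$ consist of the first $r_j$ terms of a singular value decomposition of $A_j$, chosen real for real type. The retained singular values stay bounded away from zero as $N\to\infty$.

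We have $U_j=A_jV_j\Sigma_j^{-1}$ and $V_j=A_j^*U_j\Sigma_j^{-1}$. Since $\eta(A_j)\to0$, every column $u$ of $U_j$ or $V_j$ satisfies
$$\|u\|_\infty+|\omega^*u|=o(N^{-1/4}). \tag{11}$$
For complex type, the same identities and $\zeta(A_j)\to0$ give
$$U_j^TU_j\to0,\qquad V_j^TV_j\to0. \tag{12}$$
By (11), $\|Du-u\|\to0$. Together with (4), this gives
$$\lim_{N\to\infty}\|D(A_j-A_j^{[r]})D\|_2^2=\sum_{l>r}\alpha_{j,l}^2 . \tag{13}$$

**Step 2: Gaussian overlaps.** Read the index $j$ cyclically, and put $\Gamma_j=\sqrt N\,V_{j-1}^*\Pi_jU_j$. These matrices are independent. We claim that $\Gamma_j\Rightarrow G_j$, where $G_j$ has i.i.d. standard Gaussian entries. The entries are real if both $j-1$ and $j$ have real type, and complex otherwise.

Write $U=U_j$, $V=V_{j-1}$, and $\Pi_je_i=e_{\pi(i)}$. For a fixed complex $r_j\times r_{j-1}$ matrix $\Theta$,
$$\operatorname{Re}\operatorname{tr}(\Theta\Gamma_j)=\sum_ib_{i\pi(i)},\qquad b=\sqrt N\operatorname{Re}(U\Theta V^*),$$
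where the real part is taken entrywise. By (11), we have $\omega^*b\omega\to0$ and $\max|b^\circ_{il}|\le4\max|b_{il}|\to0$. Also by (11), the variance in (Q3) differs by $o(1)$ from
$$\|\operatorname{Re}(U\Theta V^*)\|_2^2=\tfrac12\|\Theta\|_2^2+\tfrac12\operatorname{Re}\operatorname{tr}\big(\Theta\,V^*\bar V\,\Theta^T\,U^TU\big).$$
If both types are real, this equals $\|\operatorname{Re}\Theta\|_2^2$. Otherwise it tends to $\frac12\|\Theta\|_2^2$, by (12). The claim follows from (Q3) and the Cramér–Wold theorem.

Let $T^{[r]}$ be built from the $A_j^{[r]}$. Then
$$\det(I-zT^{[r]})=\det(I-z\,\Gamma_1\Sigma_1\cdots\Gamma_n\Sigma_n),\qquad\sigma(T^{[r]}/\sqrt N)=\sigma(\Sigma_1\Gamma_2\Sigma_2\cdots\Gamma_n\Sigma_n).$$
If some $r_j=0$, these are $1$ and $0$. The right-hand sides involve only matrices of fixed size. They converge jointly in law, with $\Gamma_j$ replaced by $G_j$ and $\Sigma_j$ by $\operatorname{diag}(\alpha_{j,l})_{l\le r_j}$. The limit depends only on $r$, the $\alpha_j$, and the types.

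**Step 3: removing the truncation.** Use (13), Lemma 7(b), and Mirsky's inequality $\|\sigma(B)-\sigma(B')\|_{\ell^2}\le\|B-B'\|_2$. They show that (AP) applies to $\big((\gamma_k)_{k\ge0},\sigma(T/\sqrt N)\big)$ in $\mathbb C^{\mathbb N}\times\ell^2$. So this pair converges in law, to a limit that depends only on the $\alpha_j$ and the types.

By (4), $\sigma(DA_jD)\to\alpha_j$ in $\ell^2$. For each $R$, Lemma 7(a) therefore applies with $m$ and $H$ independent of $N$. By Montel's theorem, $f$ is tight in $\mathrm{Hol}(\mathbb C)$. The Taylor coefficients identify every subsequential limit of $(f,\sigma(T/\sqrt N))$, and this completes the proof. ∎

## 6. Proof of the theorem

Let $A_j=N^{-1/2}X_j^{-1}$, with $A_j=0$ if $X_j$ is singular. Take the $\Pi_j$ independent of the $X_j$, and define $T$ and $f$ as in Section 5. The matrices $X_j\Pi_j^{-1}$ have the same joint law as the $X_j$. Hence $(F_N,S_N)$ has the same law as $(f,\sigma(T/\sqrt N))$.

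**Part (a).** By Proposition 5 and independence, $(\sigma(A_j))_{j\le n}$ converges in law to a tuple $(\alpha_j)_{j\le n}$ whose law depends only on the types. By Lemma 4, $\eta(A_j)\to0$ in probability, and so does $\zeta(A_j)$ for complex type.

By Skorokhod's theorem, we may couple these statistics for different $N$ so that they converge almost surely. We then sample the matrices from their conditional laws given the statistics. Almost surely, the resulting sequence satisfies the hypotheses of Proposition 8. Apply that proposition conditionally on the matrices, and use dominated convergence. This proves (a).

**Part (b).** When $P_N$ is invertible, the zeros of $F_N$ are its eigenvalues, with multiplicity. This happens with probability tending to one. Since $F(0)=1$, Hurwitz's theorem and (a) give convergence in law of the point processes.

Let $\nu_N(R)$ be the number of eigenvalues in $\{|z|\le R\}$. The sum in (3) is a vaguely continuous function of the point configuration. For a suitable $R$ it is bounded by $\|\varphi\|_\infty\nu_N(R)^k$. So its expectation converges to the corresponding expectation for the zeros of $F$, provided that
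$$\sup_N\mathbb E\,\nu_N(R)^p<\infty\qquad\text{for all }p\text{ and }R. \tag{14}$$

We now prove (14). By (Q1) and $\nu_N(R)\le N$, singular $P_N$ contribute $O(1)$. It is therefore enough to bound the moments of the number $\nu\le N$ of zeros of $f$ in $\{|z|\le R\}$. Since $f(0)=1$, Jensen's formula gives
$$e^\nu\le\sup_{|z|\le eR}|f(z)| .$$
Take $\delta=\delta(eR,n)$ from Lemma 7(a), and define
$$H=1+\max_j\|DA_jD\|_2^2,\qquad m=2+\min\Big\{r\ge1:\ \sum_{l>r}\sigma_l(A_j)^2\le\delta\text{ for all }j\Big\}.$$
Since $DA_jD-A_j$ has rank at most $2$, the hypotheses of Lemma 7(a) hold with these $m$ and $H$. Put $L=\frac{nm}2\log(2mH/\delta)$. Applying the lemma conditionally on the $A_j$ gives
$$\mathbb E\,e^{\nu-L}\le2. \tag{15}$$

By Lemma 4(b), $m$ is light. By (4) and $\|D\|=N^{1/4}$,
$$\log(1+\|DA_jD\|_2)\le\log(2+\|A_j\|_2)+(\log N)\,\mathbf 1_{\{\eta(A_j)>1\}} .$$
Both terms on the right are light, by Lemma 4(a) and (c). So $\log H$ is light, and hence so is $L$. Finally,
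$$\nu\le\min(L,N)+(\nu-L)_+ .$$
The first term has bounded moments because $L$ is light, and the second has bounded moments by (15). This proves (14).

The limit (3) is thus determined by the law of $F$, which depends only on the types. Ginibre factors of the same types satisfy (1), so they give the same limit.

**Part (c).** By (a) and (b), we may compute the limits with complex Ginibre factors. Their $k$-point correlation function is $\det[K_N^{(n)}(z_a,z_b)]$, by [AB]. It converges almost everywhere to $\det[K_\infty^{(n)}(z_a,z_b)]$. On compact sets it is bounded by a constant times the integrable function $\prod_ag_n(|z_a|^2)$. Dominated convergence gives the stated formula.

When $P_N$ is invertible, the eigenvalues of $NP_N^*P_N$ are the numbers $S_{N,l}^{-2}$, $l\le N$. The map $s\mapsto\sum_{l:\,s_l>0}\delta_{s_l^{-2}}$ is continuous from nonnegative sequences in $\ell^2$ to point measures on $(0,\infty)$ with the vague topology. By (a), these eigenvalues therefore have the same limit as in the complex Gaussian case, which is the process of [KZ]. ∎
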